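\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[vmargin=1in,hmargin=1in]{geometry}

\title{Corner-Free Sets Beyond the Behrend--Rankin Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds for removal lemmas, and for the density theorems that follow from them, have traditionally been derived from Behrend's sets without $3$-term progressions or from Rankin's 1961 extension of these sets. For the multidimensional Szemer\'edi theorem, this gives subsets of $[N]^d$ of density $\exp(-O((\log N)^{1/\lceil \log_2(d+1)\rceil}))$ which contain no $d$-dimensional corner. Later work improved the implied constant but, to our knowledge, not the exponent.

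We improve the exponent to $1/d$. This is an improvement in every dimension $d\geq 3$, and it shows that already in $\Z^3$ corner-free sets can be denser than any bound of Behrend's shape allows. The construction is an explicit coloring. It yields a deterministic $k$-player number-on-the-forehead protocol for Exactly-$N$ with $O_k((\log N)^{1/(k-1)})$ bits, as well as corresponding lower bounds for the simplex removal lemma and for the density Hales--Jewett theorem.
\end{abstract}

\section{Introduction}

A removal lemma says that an object which is far from avoiding some pattern contains that pattern many times, and the main quantitative question is how many. Call a $k$-uniform hypergraph on $n$ vertices {\em $\varepsilon$-far} from being $H$-free if at least $\varepsilon n^k$ edges have to be deleted in order to destroy all copies of $H$. For graphs, Gishboliner and Shapira \cite{GS} found general conditions on a forbidden family under which the number of copies is polynomial in $\varepsilon$, and general conditions under which it is not. Their negative results for finite families, like the earlier ones of Ruzsa and Szemer\'edi \cite{RS} and of Alon \cite{Alon}, rest on Behrend's construction \cite{Behrend}, and produce graphs with $\varepsilon^{c\log(1/\varepsilon)}n^{v(H)}$ copies of $H$. The bounds in the other direction are of tower type for graphs \cite{Fox} and are weaker still for hypergraphs; see the survey \cite{survey}.

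It is therefore natural to ask whether one can do substantially better than Behrend's construction and its known extensions. We study this question for the arithmetic problem that motivated the hypergraph removal lemma. Throughout the paper $[N]=\{0,\dots,N-1\}$, logarithms are to base $2$, and $e_1,\dots,e_d$ is the standard basis of $\Z^d$.

\begin{definition}\label{def:corner}
A {\em corner} in $\Z^d$ is a set of the form $\{x,\,x+re_1,\dots,x+re_d\}$, where $x\in\Z^d$ and $r\in\Z\setminus\{0\}$. We call $r$ its {\em difference}. Let $r_d(N)$ be the largest size of a subset of $[N]^d$ that contains no corner, and let $\chi_d(N)$ be the least number of colors in a coloring of $[N]^d$ with no monochromatic corner.
\end{definition}

Let us recall what is known about these functions. Ajtai and Szemer\'edi \cite{AS} proved that $r_2(N)=o(N^2)$, a fact which also follows from the triangle removal lemma. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} recently strengthened this to $r_2(N)\leq N^2\exp(-(\log N)^{c})$ for some $c>0$ and all large $N$. The statement that $r_d(N)=o(N^d)$ for every $d$ is equivalent to the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK}. Solymosi \cite{Solymosi} observed that it follows from the removal lemma for the $d$-uniform simplex, which was proved by Gowers \cite{Gowers} and by Nagle, R\"odl, Schacht and Skokan \cite{NRS,RSk}.

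The classical lower bound comes from dimension one. The map $y\mapsto y_1+2y_2+\dots+dy_d$ sends a corner to a $(d+1)$-term arithmetic progression. Hence the progression-free sets of Behrend \cite{Behrend} (for $d=2$) and of Rankin \cite{Rankin} (for every $d\geq 2$) give
\begin{equation}\label{eq:rankin}
r_d(N)\geq N^d\exp\Big(-C_d(\log N)^{1/\lceil\log(d+1)\rceil}\Big).
\end{equation}
The underlying bounds for progressions have since been sharpened; see, e.g., \cite{OBryant,EHPS}. Linial and Shraibman \cite{LS} and Green \cite{Green} obtained a better constant $C_2$ by working with corners directly, and Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman \cite{HPSSS} did the same for $C_d$ with $d\geq3$. All of these results have the same power of $\log N$ as (\ref{eq:rankin}), and we are not aware of a construction with a smaller power in any dimension.

In this paper we give such a construction in every dimension $d\geq 3$. We should say at the outset that for $d=2$ our method only recovers Behrend's exponent. In particular, we do not improve the bounds for the triangle removal lemma, nor those for arithmetic progressions.

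\subsection{The case of corners}\label{subsec:corners}

Our main result is the following.

\begin{theorem}\label{thm:corners}
For all integers $d,\ell\geq1$ we have
$$\log\chi_d(2^\ell)\leq (10d)^d\,\ell^{1/d}.$$
Consequently, for every $d$ there is $C_d$ such that for all $N\geq2$,
$$r_d(N)\geq N^d\exp\big(-C_d(\log N)^{1/d}\big).$$
\end{theorem}

For $d=3$, the bound (\ref{eq:rankin}) has Behrend's exponent $1/2$, whereas Theorem \ref{thm:corners} gives $1/3$. As $d$ grows, the gain in the exponent is exponential: to reach the exponent $1/s$ one needs dimension $2^{s-1}$ in (\ref{eq:rankin}), but only dimension $s$ in Theorem \ref{thm:corners}. Note also that if the theorem of \cite{JLLOS} extends to dimension $d$, then its exponent $c$ can be at most $1/d$.

We now describe three applications, starting with removal lemmas. Let $K^{(k)}_{k+1}$ denote the $k$-uniform simplex, that is, the complete $k$-uniform hypergraph on $k+1$ vertices. Gishboliner and Shapira \cite{GShyper} showed that the removal lemma for a $k$-uniform hypergraph $H$ has polynomial bounds only if $H$ is $k$-partite. For the simplex, (\ref{eq:rankin}) gives hypergraphs in which the density of copies is $\varepsilon^{c(\log(1/\varepsilon))^{s-1}}$ with $s=\lceil\log(k+1)\rceil$. Theorem \ref{thm:corners} allows us to take $s=k$.

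\begin{theorem}\label{thm:removal}
For every $k\geq2$ there are $\varepsilon_0,c>0$ such that for every $\varepsilon<\varepsilon_0$ and every $n\geq n_0(k,\varepsilon)$, there is a $k$-uniform hypergraph on $n$ vertices which is $\varepsilon$-far from being $K^{(k)}_{k+1}$-free and has at most $\varepsilon^{c(\log(1/\varepsilon))^{k-1}}n^{k+1}$ copies of $K^{(k)}_{k+1}$.
\end{theorem}

The second application is to communication complexity. In the {\em Exactly-$N$} problem there are $k$ players and $k$ integers $x_1,\dots,x_k\in\{0,\dots,N\}$. Player $i$ sees all of the integers except $x_i$, and the players have to decide, by writing on a common board, whether $x_1+\dots+x_k=N$. Chandra, Furst and Lipton \cite{CFL} introduced the number-on-the-forehead model with this problem and related it to colorings without monochromatic corners. The protocols based on Rankin's construction \cite{BGG,HPSSS} use $O_k((\log N)^{1/\lceil\log k\rceil})$ bits. Thus, four players were not known to do polynomially better than three.

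\begin{theorem}\label{thm:nof}
Let $N<2^\ell$ and $1\leq d\leq k-1$. Then $k$ players can solve Exactly-$N$ deterministically with at most $(d+1)\big((10d)^d\ell^{1/d}+1\big)$ bits. In particular, for fixed $k$ they need only $O_k((\log N)^{1/(k-1)})$ bits.
\end{theorem}

In the protocol all messages are sent simultaneously, and for fixed $k$ they can be computed in time polynomial in $\ell$. Taking $d=\lceil\sqrt{\log \ell/\log\log \ell}\,\rceil$ shows that $2^{O(\sqrt{\log \ell\,\log\log \ell})}$ bits suffice as soon as there are more than $d$ players.

The third application is to the density Hales--Jewett theorem \cite{FK2}. Take a word of length $n$ over the alphabet $[k]\cup\{*\}$ with at least one $*$. The $k$ words obtained by replacing all stars with the same letter form a {\em combinatorial line} in $[k]^n$. The Polymath project \cite{Polymath} constructed line-free subsets of $[k]^n$ of density $\exp(-O_k((\log n)^{1/\lceil\log k\rceil}))$. The next theorem improves this for every $k\geq4$.

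\begin{theorem}\label{thm:dhj}
For all $k,n\geq2$, the cube $[k]^n$ can be colored with $\exp(O_k((\log n)^{1/(k-1)}))$ colors so that no combinatorial line is monochromatic. In particular, it has a line-free subset of density at least $\exp(-O_k((\log n)^{1/(k-1)}))$.
\end{theorem}

\subsection{The case of general patterns}\label{subsec:patterns}

The multidimensional Szemer\'edi theorem applies to every finite configuration, and so does our construction. It will be convenient to have a name for the exponent.

\begin{definition}\label{def:depth}
A {\em pattern} is a finite set $F\subseteq\Z^d$ with at least two points. A {\em copy} of $F$ is a subset of $\Z^d$ of the form $x+rF$, where $x\in\Q^d$ and $r\in\Q\setminus\{0\}$. For an integer $s\geq 1$, we say that $F$ has {\em depth at least $s$} if for every $N\geq2$ one can color $[N]^d$ with $\exp(O_F((\log N)^{1/s}))$ colors so that no copy of $F$ is monochromatic.
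\end{definition}

Every pattern has depth at least $1$, since each point can be given its own color. Rankin's theorem says that $m$ equally spaced points on a line have depth at least $\lceil\log m\rceil$. (One passes from a dense set to a coloring by covering the grid with random translates of the set.) Our main result on general patterns is a simple geometric condition which raises the depth by one.

\begin{theorem}\label{thm:hyperplanes}
Let $F\subseteq\Z^d$ be a pattern, and let $\lambda_1,\dots,\lambda_m:\Q^d\to\Q$ be affine functions whose sum is identically $1$. If each of the sets $F_j=\{f\in F:\lambda_j(f)=0\}$ is a pattern of depth at least $s$, then $F$ has depth at least $s+1$.
\end{theorem}

For example, the condition holds if $F$ meets two distinct parallel hyperplanes in patterns of depth at least $s$. Applying it repeatedly to the facets of a simplex gives the following.

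\begin{theorem}\label{thm:dimension}
Suppose that a pattern $F$ contains affinely independent points $f_0,\dots,f_h$, where $h\geq1$, and that for all $i<j$ the points of $F$ on the line through $f_i$ and $f_j$ form a pattern of depth at least $s$. Then $F$ has depth at least $s+h-1$. In particular, every pattern whose affine span has dimension $h$ has depth at least $h$.
\end{theorem}

\subsection{A few words about the proofs}\label{subsec:words}

The outer structure of the argument is that of Behrend \cite{Behrend} and Rankin \cite{Rankin}. One replaces each integer by its vector of $D$ digits and spends $\exp(O(D))$ colors on controlling the carries; see \cite{LS,HPSSS} for this step in the setting of corners. A monochromatic corner then turns into a corner of vectors, whose difference is some nonzero $\rho\in\Z^D$. It remains to exclude such a corner by looking at a few inner products. These have about $D$ times fewer digits than the original numbers, so they can be treated recursively at a much smaller cost. With $s$ levels of recursion one gets the exponent $1/s$.

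Rankin uses the squared length of a single vector. This turns a linear progression into a quadratic one, then into a quartic one, and so on. As the degree doubles at each level, $d+1$ points support only $\lceil\log(d+1)\rceil$ levels.

The new idea is to treat each of the $d+1$ facets of the corner separately. On the $j$-th facet some linear combination $w_j$ of the digit vectors is constant, so taking inner products with $w_j$ does not raise the degree. What we get is again an ordinary corner, now in dimension $d-1$, with difference $\ip{w_j}{\rho}$. By induction we can force this difference to vanish. A single such condition is nearly useless, as it only confines $\rho$ to a hyperplane. However, the vectors $w_j$ satisfy
$$w_0-w_1-\dots-w_d=\rho,$$
and so the $d+1$ conditions together give $\ip{\rho}{\rho}=0$. Each level therefore uses up one point of the pattern, rather than half of them.

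\subsection{Organization}

Section \ref{sec:colorings} contains the proofs of Theorems \ref{thm:corners}, \ref{thm:hyperplanes} and \ref{thm:dimension}, with two auxiliary lemmas deferred to Subsection \ref{subsec:aux}. Theorems \ref{thm:removal}, \ref{thm:nof} and \ref{thm:dhj} are deduced from Theorem \ref{thm:corners} in Section \ref{sec:applications}. None of the proofs relies on an external result.

\section{Colorings with Few Colors}\label{sec:colorings}

We begin with some notation. Fix integers $q\geq2$ and $D,M\geq1$. For $x\in[q^D]$, let $\bar x\in[q]^D$ be the vector of digits of $x$ in base $q$, so that $x=\sum_{p=0}^{D-1}\bar x(p)q^p$. The {\em type} of $x$ is the vector
$$\tau(x)=\big(\lfloor M\bar x(p)/q\rfloor\big)_{p=0}^{D-1}\in[M]^D.$$
The following standard lemma says that short linear relations between differences of numbers of equal type hold digit by digit.

\begin{lemma}\label{lem:digits}
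Let $x,x',y,y'\in[q^D]$ satisfy $\tau(x)=\tau(x')$ and $\tau(y)=\tau(y')$, and let $\alpha,\beta$ be integers with $|\alpha|+|\beta|\leq M$. If $\alpha(x-x')=\beta(y-y')$, then $\alpha(\bar x-\bar x')=\beta(\bar y-\bar y')$.
\end{lemma}

Let $b_d(\ell)=\lceil\log\chi_d(2^\ell)\rceil$. In other words, $b_d(\ell)$ is the least $b$ such that $[2^\ell]^d$ can be colored by binary strings of length $b$ with no monochromatic corner. The key step in the proof of Theorem \ref{thm:corners} is the following recursion.

\begin{lemma}\label{lem:recursion}
Let $d\geq2$, and let $\ell,D,t$ be positive integers with $Dt\geq \ell$. Then
$$b_d(\ell)\leq dD+(d+1)\cdot b_{d-1}\big(2t+\lceil\log(dD)\rceil\big).$$
\end{lemma}

We first show how the theorems follow from these lemmas, which are proved in Subsection \ref{subsec:aux}.

\begin{proof}[Proof of Theorem \ref{thm:corners}]
We prove by induction on $d$ that
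\begin{equation}\label{eq:b}
b_d(\ell)\leq(10d)^d\,\ell^{1/d}\qquad\text{for every }\ell\geq1.
\end{equation}
For $d=1$, giving each point its own color shows that $b_1(\ell)\leq \ell$. Now let $d\geq2$, and put $u=\ell^{1/d}\geq1$ and $A=(10(d-1))^{d-1}$. We apply Lemma \ref{lem:recursion} with
$$D=\lceil u\rceil\leq2u,\qquad t=\lceil u^{d-1}\rceil\leq2u^{d-1},$$
noting that $Dt\geq u^d=\ell$. Set $\ell'=2t+\lceil\log(dD)\rceil$. Since $\lceil\log(dD)\rceil\leq dD\leq2du^{d-1}$, we have
$$\ell'\leq(4+2d)u^{d-1}\leq(8u)^{d-1}.$$
By the induction hypothesis, $b_{d-1}(\ell')\leq8Au$. Therefore
$$b_d(\ell)\leq2du+8(d+1)Au\leq14dAu\leq(10d)^du,$$
where the last inequality holds because $(10d)^d=10d\cdot\big(\frac{d}{d-1}\big)^{d-1}A\geq20dA$. This proves (\ref{eq:b}), and hence the first assertion.

For the second assertion, take $\ell=\lceil\log N\rceil$ and restrict the coloring to $[N]^d$. The largest color class contains no corner and has at least $N^d/\chi_d(2^\ell)$ points.
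\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperplanes}]
All implied constants in this proof may depend on $F$ and on $\lambda_1,\dots,\lambda_m$. Choose a positive integer $c$ such that every $c\lambda_j$ has integer coefficients, and write $c\lambda_j=L_j+c_j$, where $L_j$ is a linear form and $c_j$ is a constant. By assumption,
\begin{equation}\label{eq:sum}
\sum_{j=1}^mL_j=0,\qquad\sum_{j=1}^mc_j=c\neq0.
\end{equation}
Let $N\geq2$ and set
$$D=\big\lceil(\log N)^{1/(s+1)}\big\rceil,\qquad q=\lceil N^{1/D}\rceil,\qquad M=2\max_{f,g\in F}\|f-g\|_\infty.$$
For $y\in[N]^d$ write $\bar y=(\bar y_1,\dots,\bar y_d)$ for the $d$-tuple of digit vectors of its coordinates. Substituting these vectors into $L_j$ gives a vector $L_j(\bar y)\in\Z^D$. Define
$$\psi_j(y)=\big(\ip{L_j(\bar y)}{\bar y_1},\dots,\ip{L_j(\bar y)}{\bar y_d}\big)\in\Z^d.$$
All values of $\psi_j$ lie in a box of side $N'=O(Dq^2)$, and we have $\log N'=O((\log N)^{s/(s+1)})$. Since $F_j$ has depth at least $s$, this box has a coloring $\varphi_j$ with $\exp(O((\log N)^{1/(s+1)}))$ colors and no monochromatic copy of $F_j$. We give $y$ the color
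$$\big(\tau(y_1),\dots,\tau(y_d),\ \varphi_1(\psi_1(y)),\dots,\varphi_m(\psi_m(y))\big).$$
There are $M^{dD}$ choices for the types, so the total number of colors is $\exp(O((\log N)^{1/(s+1)}))$.

Assume, by contradiction, that the points $y^f=x+rf$, $f\in F$, form a monochromatic copy of $F$. Fix $g,g'\in F$ and a coordinate $i$ with $g_i\neq g'_i$, and put
$$\rho=\frac{\bar y^{g'}_i-\bar y^g_i}{g'_i-g_i}\in\Q^D.$$
As $r\neq0$ we have $y^{g'}_i\neq y^g_i$, and so $\rho\neq0$. For every $f\in F$ and every coordinate $a$,
$$(g'_i-g_i)(y^f_a-y^g_a)=(f_a-g_a)(y^{g'}_i-y^g_i).$$
The two numbers in each of the differences $y^f_a-y^g_a$ and $y^{g'}_i-y^g_i$ have the same type. Hence, by our choice of $M$, Lemma \ref{lem:digits} gives $\bar y^f_a-\bar y^g_a=(f_a-g_a)\rho$. Setting $X_a=\bar y^g_a-g_a\rho\in\Q^D$ and $X=(X_1,\dots,X_d)$, we obtain
$$\bar y^f_a=X_a+f_a\rho\qquad\text{for all }f\in F\text{ and }1\leq a\leq d.$$

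Now fix $j$. If $f\in F_j$ then $L_j(f)=-c_j$, so $L_j(\bar y^f)$ equals
$$w_j:=L_j(X)-c_j\rho,$$
which does not depend on $f$. It follows that for every $f\in F_j$,
$$\psi_j(y^f)=\big(\ip{w_j}{X_1},\dots,\ip{w_j}{X_d}\big)+\ip{w_j}{\rho}\cdot f.$$
These points all have the same color under $\varphi_j$, and they would form a copy of $F_j$ if $\ip{w_j}{\rho}$ were nonzero. Thus $\ip{w_j}{\rho}=0$ for every $j$. But (\ref{eq:sum}) gives $\sum_jw_j=-c\rho$, so $\ip{\rho}{\rho}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
We use induction on $h$. The case $h=1$ holds because a monochromatic copy of $F$ contains a monochromatic copy of every pattern contained in $F$. Let $h\geq2$. By affine independence there are affine functions $\lambda_1,\dots,\lambda_h:\Q^d\to\Q$ such that $\lambda_j(f_j)=1$ and $\lambda_j(f_i)=0$ for all $i\in\{0,\dots,h\}\setminus\{j\}$. Put $\lambda_0=1-\lambda_1-\dots-\lambda_h$, and note that $\lambda_0(f_i)=0$ for all $i\neq0$. For every $0\leq j\leq h$, the set $F_j=\{f\in F:\lambda_j(f)=0\}$ contains the $h$ points $f_i$, $i\neq j$, together with all points of $F$ on the lines joining them. By the induction hypothesis $F_j$ has depth at least $s+h-2$, so by Theorem \ref{thm:hyperplanes} $F$ has depth at least $s+h-1$. The last assertion of the theorem is the case $s=1$.
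\end{proof}

\subsection{Proofs of Auxiliary Lemmas}\label{subsec:aux}

\begin{proof}[Proof of Lemma \ref{lem:digits}]
Put $E=\alpha(\bar x-\bar x')-\beta(\bar y-\bar y')\in\Z^D$. Corresponding digits of two numbers of the same type differ by less than $q/M$. Hence $|E(p)|<q$ for every $p$. On the other hand, the assumption says that $\sum_pE(p)q^p=0$. If $E\neq0$ and $p$ is the least index with $E(p)\neq0$, then this equation shows that $q$ divides $E(p)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:recursion}]
Set $q=2^t$ and $M=2$, so that $[2^\ell]\subseteq[q^D]$ and a type is a string of $D$ bits. Put $\ell'=2t+\lceil\log(dD)\rceil$, and fix a coloring $\varphi$ of $[2^{\ell'}]^{d-1}$ by strings of $b_{d-1}(\ell')$ bits with no monochromatic corner.

For $y\in[2^\ell]^d$ let $\sigma(y)=\bar y_1+\dots+\bar y_d\in\Z^D$, and define $d+1$ points of $\Z^{d-1}$ by
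$$\psi_0(y)=\big(\ip{\sigma(y)}{\bar y_a}\big)_{1\leq a\leq d-1},\qquad
\psi_j(y)=\big(\ip{\bar y_j}{\bar y_a}\big)_{1\leq a\leq d,\ a\neq j}\quad(1\leq j\leq d).$$
Their coordinates are nonnegative integers smaller than $dDq^2\leq2^{\ell'}$. We give $y$ the color
$$\big(\tau(y_1),\dots,\tau(y_d),\ \varphi(\psi_0(y)),\dots,\varphi(\psi_d(y))\big),$$
which is a string of $dD+(d+1)b_{d-1}(\ell')$ bits.

Assume, by contradiction, that $y^0=x$ and $y^i=x+re_i$, $1\leq i\leq d$, form a monochromatic corner. Comparing the colors of $y^0$ and $y^i$, we see that $\tau(x_i+r)=\tau(x_i)$ for every $1\leq i\leq d$. By Lemma \ref{lem:digits} with $\alpha=\beta=1$, the vector
$$\rho=\overline{x_i+r}-\overline{x_i}$$
does not depend on $i$. It is nonzero because $r\neq0$. Thus, for all $1\leq i,a\leq d$,
\begin{equation}\label{eq:vector_corner}
\bar y^i_a=\begin{cases}\bar x_a+\rho&\text{if }a=i,\\ \bar x_a&\text{if }a\neq i.\end{cases}
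\end{equation}

First, let $1\leq j\leq d$ and consider the $d$ points $y^i$ with $i\in\{0,\dots,d\}\setminus\{j\}$. All of them have $\bar y^i_j=\bar x_j$. So by (\ref{eq:vector_corner}), for $i\notin\{0,j\}$ the point $\psi_j(y^i)$ is obtained from $\psi_j(y^0)$ by adding $\ip{\bar x_j}{\rho}$ to the coordinate indexed by $i$. If this number were nonzero, the images of our $d$ points under $\psi_j$ would form a corner in $[2^{\ell'}]^{d-1}$ that is monochromatic under $\varphi$. We conclude that
\begin{equation}\label{eq:facet_j}
\ip{\bar x_j}{\rho}=0\qquad\text{for every }1\leq j\leq d.
\end{equation}

Next, consider the $d$ points $y^1,\dots,y^d$. By (\ref{eq:vector_corner}), each of them satisfies $\sigma(y^i)=w$, where $w=\bar x_1+\dots+\bar x_d+\rho$. Hence
$$\psi_0(y^d)=\big(\ip{w}{\bar x_a}\big)_{1\leq a\leq d-1},\qquad\psi_0(y^i)=\psi_0(y^d)+\ip{w}{\rho}e_i\quad(1\leq i\leq d-1).$$
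These points also have the same color under $\varphi$, so in the same way we get
\begin{equation}\label{eq:facet_0}
\ip{w}{\rho}=0.
\end{equation}
By (\ref{eq:facet_j}) and (\ref{eq:facet_0}),
$$\ip{\rho}{\rho}=\ip{w}{\rho}-\sum_{j=1}^d\ip{\bar x_j}{\rho}=0,$$
contradicting $\rho\neq0$.
\end{proof}

\section{Applications}\label{sec:applications}

The three reductions in this section are known, and are due to Solymosi \cite{Solymosi}, to Chandra, Furst and Lipton \cite{CFL}, and to Polymath \cite{Polymath}, respectively. We include the details for completeness.

\subsection{Proof of Theorem \ref{thm:removal}}

Put $C=(10k)^k$. We assume that $\varepsilon$ is small enough that $\varepsilon\leq(4k)^{-2k}$ and that
$$\ell:=\left\lfloor\left(\frac{\log(1/\varepsilon)}{2C}\right)^k\right\rfloor\geq1.$$
Let $N=2^\ell$. By Theorem \ref{thm:corners} there is a set $A\subseteq[N]^k$ with no corner such that $|A|\geq2^{-C\ell^{1/k}}N^k\geq\sqrt{\varepsilon}N^k$.

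Define a $k$-uniform hypergraph $R$ on $2kN$ vertices as follows. Its vertex set is the disjoint union of $k$ copies $V_1,\dots,V_k$ of $[N]$ and a copy $V_{k+1}$ of $[kN]$. For each $a\in A$ we place a simplex on the vertices
$$a_1\in V_1,\ \dots,\ a_k\in V_k,\quad a_1+\dots+a_k\in V_{k+1}.$$
Any $k$ of these vertices determine $a$, so these $|A|$ simplices are edge-disjoint.

We claim that $R$ has no other simplices. Any two vertices of a simplex lie in a common edge, so a simplex has exactly one vertex in each part. Call these vertices $x_1,\dots,x_k,z$, and put $x=(x_1,\dots,x_k)$ and $r=z-x_1-\dots-x_k$. The edge that omits $z$ shows that $x\in A$, and the edge that omits $x_i$ shows that $x+re_i\in A$. Since $A$ has no corner we must have $r=0$, which proves the claim.

Now let $n\geq2kN$ and put $p=\lfloor n/(2kN)\rfloor\geq n/(4kN)$. Let $G$ be obtained from $R$ by replacing every vertex with a copy of $\Z/p\Z$, replacing every edge with the corresponding complete $k$-partite hypergraph, and adding isolated vertices so that there are $n$ vertices in total. Over each simplex of $R$ there are $p^k$ edge-disjoint simplices of $G$, namely the $(k+1)$-tuples whose sum is $0$ modulo $p$. Hence $G$ has at least
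$$|A|p^k\geq\sqrt{\varepsilon}\,(4k)^{-k}n^k\geq\varepsilon n^k$$
edge-disjoint simplices, and so it is $\varepsilon$-far from being $K^{(k)}_{k+1}$-free. On the other hand, every simplex of $G$ lies over a simplex of $R$. Their number is therefore
$$|A|p^{k+1}\leq N^k(n/N)^{k+1}=2^{-\ell}n^{k+1}.$$
As $\ell\geq\frac12(\log(1/\varepsilon)/2C)^k$, the theorem holds with $c=\frac12(2C)^{-k}$. \qed

\subsection{Proof of Theorem \ref{thm:nof}}

The players agree on a coloring of $[2^\ell]^d$ by strings of $b_d(\ell)$ bits with no monochromatic corner. Only players $1,\dots,d+1$ write on the board. Put $r=N-x_1-\dots-x_k$ and $y^0=(x_1,\dots,x_d)$. Player $d+1$ sees $y^0$ and writes its color. For $1\leq i\leq d$, player $i$ can compute $x_i+r=N-\sum_{j\neq i}x_j$, and therefore knows the point $y^i=y^0+re_i$. If $x_i+r<0$, this player writes an objection. Otherwise $y^i\in[2^\ell]^d$, and the player writes its color. The input is accepted if there are no objections and all colors agree.

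If $r=0$ then all the points coincide and the input is accepted. If $r\neq0$ and there are no objections, then $y^0,\dots,y^d$ form a corner, so their colors do not all agree. Each of the $d+1$ messages has at most $b_d(\ell)+1$ bits, and the required bound follows from (\ref{eq:b}). \qed

\subsection{Proof of Theorem \ref{thm:dhj}}

For a word $v\in[k]^n$, let $\nu(v)\in[n+1]^{k-1}$ be the vector whose $i$-th coordinate is the number of occurrences of the letter $i$ in $v$, for $1\leq i\leq k-1$. Consider a combinatorial line with $r\geq1$ stars, and let $v^i$ be its word in which the stars are replaced by the letter $i$. Then $\nu(v^i)=\nu(v^0)+re_i$ for every $1\leq i\leq k-1$, so $\nu$ maps the line onto a corner in $\Z^{k-1}$. By Theorem \ref{thm:corners}, the grid $[n+1]^{k-1}$ can be colored with $\exp(O_k((\log n)^{1/(k-1)}))$ colors so that no corner is monochromatic. Giving $v$ the color of $\nu(v)$ yields the required coloring of $[k]^n$, and its largest color class is the required set. \qed

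\end{document}
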